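\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Ht}{\widetilde H}

\begin{document}

\title{Smooth rotating solutions of the 2D Euler equations:\\ from radial vortices to corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $m\geq2$ we construct global branches of $m$-fold, uniformly rotating, $C^\infty_c$ vorticities which start at a smooth radial vortex and approach stagnation. For large $m$, and for every $m\ge3$ if the vortex has a concentrated core, the branch ends at a $C_c^\infty$ solution whose support has $m$ corners. The same estimate proves, for large $m$, the conjecture that the branch of rotating patches ends at a patch with right angles.
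\end{abstract}

\tableofcontents

\section{Introduction}

The vorticity of an ideal incompressible fluid filling the plane evolves according to
\begin{align}\label{euler}
\pa_t\omega+v\cdot\nabla\omega=0,\qquad v=(\pa_2N\omega,-\pa_1N\omega),\qquad N\omega=-\frac1{2\pi}\log|\cdot|*\omega .
\end{align}
Our goal is to follow smooth, compactly supported, uniformly rotating solutions of \eqref{euler} beyond the perturbative regime, and to identify the solution at which the family ends.

Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} obtained $m$-fold rotating vorticities of class $C^2_c$, for each $m\ge2$, by local bifurcation from the circular patch. Radu and Stevenson \cite{RS} reached $C^\infty_c$ and showed that every nondegenerate rotating patch is a limit of such solutions. In both works the vorticity falls from $1$ to $0$ across a layer whose width is a small parameter. Garc\'ia, Hmidi and Soler \cite{GHS} and Garc\'ia, Hmidi and Mateu \cite{GHM} bifurcated locally from nonconstant radial profiles which jump at the edge of their support. Enciso, Fern\'andez and Ruiz \cite{EFR} found $C^k$ rotating flows with compactly supported velocity near radial ones. Restrictions on the angular velocity are proved in \cite{GPSY}. We know of no global continuation result for smooth vorticities bifurcating from a radial vortex.

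More is known about rotating patches. They were computed by Deem and Zabusky \cite{DZ} and constructed near the disk in \cite{Bu,HMV}. The work of Wu, Overman and Zabusky \cite{WOZ,Ov} indicates that for $m\geq 3$ the branch ends at a patch with right angles. Hassainia, Masmoudi and Wheeler \cite{HMW} continued the branch until the relative angular velocity on the boundary becomes arbitrarily small, and conjectured that patches with corners arise as limits along their curve. Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of a Lipschitz rotating patch are right angles. Recently Huang, Tong and Zheng \cite{HTZ} constructed patches with such corners for all $m\ge12$. They use a direct fixed point argument which does not connect these patches to the disk, and they record the conjecture of \cite{HMW} as open.

Theorem \ref{main} below gives a global branch of $C_c^\infty$ solutions for every $m\ge2$ and every monotone profile which is flat at the center and carries a linear $m$-fold wave. The profile need not be close to a patch. For $m\geq m_0$, an absolute constant, the theorem also determines the end of the branch. For $3\le m<m_0$ it does so for profiles with a concentrated core. Theorem \ref{patch} proves the conjecture of \cite{HMW} for $m\ge m_0$. There are two main obstacles.

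\begin{itemize}
\item The relation between vorticity and stream function must be allowed to change along the branch. As in \cite{CCG} we prescribe the vorticity carried by each level curve. We label a curve by the point where it meets an axis of symmetry. The problem then becomes a compact fixed point equation in a cone, with only one bifurcation point.
\item The level curves could overturn or pinch off before a corner forms. We exclude this by proving that one fixed Cartesian derivative of the stream function keeps its sign. Inside the support this follows from the maximum principle. On the boundary it follows from an inequality which is linear in the vorticity, and hence insensitive to the profile. This inequality sharpens a monotonicity property found in \cite{HTZ}.
\end{itemize}

Section \ref{equations} sets up the problem and states the results, and section \ref{checking} proves them. Appendix \ref{basic} contains the kernels that we use, and Appendix \ref{slope} the boundary inequality.

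The continuation follows the scheme of Rabinowitz \cite{Ra} and Dancer \cite{Da}. It rests on the fixed point index, whose properties we take from \cite[Section 11]{Am}.

\begin{theorem}[Fixed point index]\label{index}
Let $\K$ be a closed convex subset of a Banach space. To each bounded relatively open $O\subset\K$ and each continuous compact $G:\overline O\to\K$ without fixed points on $\pa O$ one can assign an integer $i(G,O)$ such that:
\begin{enumerate}
\item $i(G,O)=1$ if $G$ is a constant belonging to $O$.
\item $i$ is additive over disjoint open subsets of $O$ which together contain all the fixed points. It vanishes if there are no fixed points.
\item If $\OO\subset[a,b]\times\K$ is bounded and relatively open, and $G:\overline\OO\to\K$ is continuous and compact with $G(\lambda,\Psi)\ne\Psi$ on $\pa\OO$, then the index of $G(\lambda,\cdot)$ on the slice $\OO_\lambda$ is independent of $\lambda$.
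\end{enumerate}
\end{theorem}

\section{The equations}\label{equations}

Fix $m\ge2$ and write $x=re^{i\theta}$. Let $B$ be the open unit disk, $T=(1,0)$ and $S=\{r>0,\ 0<\theta<\pi/m\}$. A function is \emph{symmetric} if it is even and $2\pi/m$-periodic in $\theta$. The vorticity $\omega(e^{-i\lambda t}x)$ solves \eqref{euler} if $\omega$ is locally a function of the relative stream function
$$\Psi=N\omega+\tfrac\lambda2|x|^2+\text{const}.$$
The critical points of $\Psi$ are called stagnation points.

A \emph{smooth profile} is a nonincreasing $f\in C^\infty([0,\infty))$ such that $f=1$ on $[0,r_0]$ for some $r_0\in(0,1)$, $f>0$ on $[0,1)$ and $f=0$ on $[1,\infty)$. The \emph{patch profile} is $f=1_{[0,1)}$, with $r_0=1$. In both cases $\mu=-df$ is a probability measure on $[r_0,1]$.

Let $\gamma(r)=\Psi(r,0)$ denote the restriction of $\Psi$ to the ray $\theta=0$, and define
\begin{align*}
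\K&=\{\Psi\in C^1(\overline B):\ \Psi\text{ symmetric},\ \Psi_\theta\le0\text{ in }S\cap B,\ \Psi(T)=0\},\\
\U&=\{\Psi\in\K:\ \gamma'<0\text{ on }[r_0,1],\ \gamma>\gamma(r_0)\text{ on }[0,r_0)\}.
\end{align*}
The set $\K$ is a closed convex cone and $\U$ is relatively open in it. For $\Psi\in\U$ and $r_0\le t\le1$ put
$$D_t=\{x\in B:\Psi(x)>\gamma(t)\},\qquad \omega=\omega[\Psi]=\int1_{D_t}\,d\mu(t).$$
Thus $\omega=F(\Psi)$ on $\overline B$, where $F(s)=\mu\{t:\gamma(t)<s\}$ is nondecreasing and vanishes for $s\le0$. Since $D_t\subset\{|x|<t\}$,
\begin{align}\label{trace}
\omega(r,0)=F(\gamma(r))=f(r),\qquad 0\le\omega(x)\le f(|x|).
\end{align}
By a \emph{solution} we mean a pair $(\lambda,\Psi)\in\RR\times\U$ with
\begin{align}\label{fixed}
\Psi=\G[\lambda,\Psi]:=N\omega-N\omega(T)+\tfrac\lambda2(|x|^2-1),\qquad\omega=\omega[\Psi].
\end{align}
This formula extends $\Psi$ to the plane, and $\omega$ rotates with angular velocity $\lambda$.

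\subsection{Radial solutions}

The angular velocity of the vortex $f(|x|)$ is $A(r)=r^{-2}\int_0^rf(t)t\,dt$. It is nonincreasing and at most $\frac12$. Let
$$\lambda_*=A(1),\qquad\Psi_\lambda(r)=\int_r^1(A(t)-\lambda)t\,dt.$$
By \eqref{trace}, the radial solutions are exactly the pairs $(\lambda,\Psi_\lambda)$ with $\lambda<\lambda_*$.

Let $f$ be smooth. Then $A>\lambda_*$ on $[0,1)$, and in particular $\lambda_*<\frac12$. For bounded $V\ge0$, let $\Lambda[V]$ be the norm on $L^2((0,1),t\,dt)$ of the operator with kernel
$$\sqrt{V(r)}\,g(r,t)\sqrt{V(t)},\qquad g(r,t)=\frac1{2m}\left(\frac{\min(r,t)}{\max(r,t)}\right)^m.$$
It is monotone in $V$ and continuous under bounded pointwise convergence. Set
$$V_\lambda(r)=\frac{-f'(r)}{r(A(r)-\lambda)}.$$
The function $\lambda\mapsto\Lambda[V_\lambda]$ is continuous on $(-\infty,\lambda_*)$ and tends to $0$ at $-\infty$. It is strictly increasing, because $V_{\lambda'}\ge\frac{1-2\lambda}{1-2\lambda'}V_\lambda$ for $\lambda<\lambda'$. We will assume that
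\begin{align}\tag{K}\label{kelvin}
\lim_{\lambda\uparrow\lambda_*}\Lambda[V_\lambda]>1.
\end{align}
Then there is exactly one $\lambda_m<\lambda_*$ with $\Lambda[V_{\lambda_m}]=1$. It is the speed of the linear $m$-fold Kelvin wave of $f$.

A sufficient condition for \eqref{kelvin} is
\begin{align}\label{sufficient}
r^mf(r)>m(1-r^2)\quad\text{for some }r\in(0,1).
\end{align}
Indeed, the test function $\sqrt{V_\lambda}\,1_{[r,1]}$ gives $\Lambda[V_\lambda]\ge r^mf(r)/(2m(A(r)-\lambda))$, and $A(r)-\lambda_*\le(1-r^2)A(r)\le(1-r^2)/2$. For example, \eqref{sufficient} holds whenever $r_0\ge1-\frac1{3m}$.

\subsection{Rescaling and main results}

To describe the level curves we use the conformal coordinates
\begin{align}\label{coords}
y=m\log\frac1r,\qquad\ph=m\theta\in\RR/2\pi\mathbb Z,\qquad\ep=\frac2m .
\end{align}
Then $B=\{y>0\}$, $S=\{0<\ph<\pi\}$, $r^2=e^{-\ep y}$, and $T$ is the point $y=\ph=0$.

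Appendix \ref{slope} provides absolute constants $\delta\in(0,\frac\pi{12}]$, $\kappa=\cot\delta$ and $m_0\ge3$, and numbers $\eta_m\in(0,1)$ depending only on $m$. The description of the end of the branch requires
\begin{align}\tag{H}\label{hyp}
m\ge m_0,\qquad\text{or}\qquad m\ge3\ \text{ and }\ f(\eta_m)\le\eta_m\lambda_*.
\end{align}

\begin{theorem}\label{main}
Let $m\ge2$ and let $f$ be a smooth profile satisfying \eqref{kelvin}. There is a connected set $\CC$ of solutions, containing $(\lambda_m,\Psi_{\lambda_m})$, with the following properties.
\begin{enumerate}
\item All its other elements are nonradial and satisfy $\Psi_\theta<0$ in $S$. The vorticity belongs to $C_c^\infty(\RR^2)$ and varies continuously on $\CC$ in every $C^k$ norm.
\item Along some sequence in $\CC$, the vorticities stay at a positive $L^1$ distance from $f(|x|)$, and the minimum of $|\nabla\Psi|$ over the transition layer $\{x\in\overline B:0\le\Psi\le\gamma(r_0)\}$ tends to $0$.
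\item Assume also \eqref{hyp}. Then on all of $\CC$ the level curves $\pa D_t$ are polar graphs $r=R_t(\theta)$ with $|R_t'|\le\kappa R_t$. Every sequence in $\CC$ has a subsequence along which $\lambda$ converges and $\omega$ converges in every $C^k$. Some of these limits do not belong to $\CC$.

Each such limit is a uniformly rotating $C_c^\infty$ vorticity with $\omega(r,0)=f(r)$. The boundary of its support is a polar graph which is smooth except at the $m$ points $e^{2\pi ij/m}$. These are hyperbolic stagnation points, and corners with interior angle in $(\frac\pi2,\pi)$. The origin is the only other stagnation point in the support.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every $m\ge3$ there is a uniformly rotating vorticity in $C_c^\infty(\RR^2)$ whose support is a curvilinear polygon with exactly $m$ corners. It is joined to a radial vortex by a connected set of rotating $C_c^\infty$ vorticities.
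\end{corollary}
\begin{proof}
Take $f(r)=(1-s)f_1(r/\eta_m)+sf_2(r)$, with $f_1,f_2$ smooth profiles and $0<s\le\frac12$. Then $f(\eta_m)\le s$, while $\lambda_*$ has a positive lower bound independent of $s$ and $f_2$. So \eqref{hyp} holds for a small $s$. Now choose $r<1$ with $sr^m>m(1-r^2)$ and take $f_2=1$ on $[0,r]$. This gives \eqref{sufficient}.
\end{proof}

By \cite[Theorem 1.1]{HMW} there is a continuous curve of rotating patches $D(s)$, $s\ge0$, which starts at $B$ with $\lambda=\frac{m-1}{2m}$. The patches are normalized to have logarithmic capacity $1$. For $s>0$ the boundary is an analytic symmetric graph $r=R(\theta)$ with $R'<0$ on $(0,\pi/m)$, and $\min_{\pa D(s)}|\Psi_r|\to0$ as $s\to\infty$.

\begin{theorem}\label{patch}
Let $m\ge m_0$. Then $|R'|\le\kappa R$ along the whole curve. Every sequence $s_n\to\infty$ has a subsequence along which the graphs converge uniformly to the boundary of a rotating patch. This boundary consists of $m$ arcs of class $C^1$ which meet at right angles.
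\end{theorem}

\begin{rem}
Condition \eqref{kelvin} is sharp for \eqref{fixed}: if it fails, Lemma \ref{mode} shows that no radial solution is a limit of nonradial ones. We have not computed $m_0$, and we do not claim to lower the threshold $12$ of \cite{HTZ} for the existence of a patch with corners. When \eqref{hyp} fails we prove only parts 1 and 2 of Theorem \ref{main}.
\end{rem}

\section{Continuation of the branch and proof of Theorems \ref{main} and \ref{patch}}\label{checking}

\subsection{Step 1. Compactness and regularity}

Every solution, for either kind of profile, satisfies
\begin{align}\label{upper}
\lambda<-\pa_rN\omega(T)=\frac1{2\pi}\int_B\frac{1-x_1}{|T-x|^2}\,\omega(x)\,dx\le\lambda_*.
\end{align}
The first inequality is $\gamma'(1)<0$, and the second follows from \eqref{trace}. In the rest of Steps 1--3 the profile is smooth.

Define $\varrho(x)\in[r_0,1]$ by requiring $\gamma(\varrho(x))$ to be the point of $[0,\gamma(r_0)]$ nearest to $\Psi(x)$. Since $f'(r_0)=f'(1)=0$, we have $F\in C^1(\RR)$ and
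\begin{align}\label{rho}
\omega=f(\varrho),\qquad F'(\Psi)=f'(\varrho)/\gamma'(\varrho).
\end{align}
If $\Psi_n\to\Psi$ uniformly and the limit $\gamma$ is strictly decreasing on $[r_0,1]$, then $\varrho_n\to\varrho$ uniformly.

\begin{lemma}\label{regular}
The map $\G:\RR\times\U\to\K$ is continuous, and its image is relatively compact when $\lambda$ is bounded. Suppose that a family of solutions with bounded $\lambda$ satisfies $-\gamma'(r)\ge c(1-r)^\nu$ on $[r_0,1]$ for fixed $c,\nu>0$. Then its vorticities are bounded in every $C^k(\RR^2)$.
\end{lemma}
\begin{proof}
By \eqref{rho}, $\Psi\mapsto\omega$ is continuous into the unit ball of $L^\infty(B)$. The operator $N:L^\infty(B)\to C^1(\overline B)$ is compact. As $\omega$ is symmetric and nonincreasing in $\theta$ on $S$, Lemma \ref{angular} gives $\G\in\K$.

Suppose that $\Psi$ is bounded in $C^k(\overline B)$, which is true for $k=1$. Differentiate $F(\gamma)=f$ on $[r_0,1]$. For $1\le j\le k$ we find that $F^{(j)}(\gamma)$ is a sum of terms $f^{(l)}(\gamma')^{1-2j}$, $l\geq1$, multiplied by polynomials in $\gamma',\dots,\gamma^{(j)}$. Each $f^{(l)}$ vanishes to infinite order at $r_0$ and at $1$, so $F$ is bounded in $C^k(\RR)$. Since $\Psi\le0$ on $\pa B$, the extension of $F(\Psi)$ by zero is bounded in $C^k(\RR^2)$. Hence $\Psi$ is bounded in $C^{k+1}(\overline B)$, and we conclude by induction.
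\end{proof}

In particular all solutions are smooth. If solutions converge in $\RR\times\U$, their vorticities converge in every $C^k$.

\subsection{Step 2. The first Fourier mode}

For $\Psi\in\U$, the coefficient of $\cos m\theta$ is
$$q(r)=-\frac2\pi\int_0^{\pi/m}\Psi_\theta\sin m\theta\,d\theta\ge0,$$
and $q\equiv0$ only if $\Psi$ is radial. Since $\omega_\theta=F'(\Psi)\Psi_\theta$, the corresponding coefficient of $\omega$ is $Vq$, where $V(r)$ is a weighted average of $F'(\Psi)$ over $|x|=r$. Where $q(r)=0$ we take the unweighted average. The coefficient of $N\omega$ is
$$L_Vq(r)=\int_0^1g(r,t)V(t)q(t)\,t\,dt.$$
Using $\sqrt Vq$ as a test function in the first case and as a weight in Schur's test in the second, we get
\begin{align}\label{schur}
q\le L_Vq,\ q\not\equiv0\ \Longrightarrow\ \Lambda[V]\ge1;\qquad\quad q\ge L_Vq,\ q>0\text{ on }(0,1]\ \Longrightarrow\ \Lambda[V]\le1.
\end{align}
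By \eqref{rho}, if $\Psi\to\Psi_\lambda$ in $C^1$, then $V\to V_\lambda$. The convergence is uniform if $\lambda<\lambda_*$, and locally uniform in $[0,1)$ if $\lambda=\lambda_*$.

\begin{lemma}\label{mode}
The angular velocities of the nonradial solutions are bounded. If nonradial solutions converge to $(\lambda,\Psi_\lambda)$ with $\lambda<\lambda_*$, then $\Lambda[V_\lambda]=1$. Under \eqref{kelvin} they cannot converge to $(\lambda_*,\Psi_{\lambda_*})$.
\end{lemma}
\begin{proof}
A nonradial solution has $q=L_Vq>0$ on $(0,1]$, so $\Lambda[V]=1$. This proves the second claim. Since $|\nabla N\omega|\le C$, we have $-\gamma'\ge|\lambda|r_0-C$ on $[r_0,1]$ when $\lambda<0$. Thus $V\to0$ as $\lambda\to-\infty$, which together with \eqref{upper} proves the first claim.

Convergence to $\Psi_{\lambda_*}$ would give $\Lambda[V_\lambda1_{[0,b]}]\le\Lambda[V_{\lambda_*}1_{[0,b]}]\le1$ for all $b<1$ and $\lambda<\lambda_*$. Letting $b\to1$ contradicts \eqref{kelvin}.
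\end{proof}

\begin{lemma}\label{jump}
Assume \eqref{kelvin}. The index of $\G[\lambda,\cdot]$ on a small ball of $\K$ around $\Psi_\lambda$ is $1$ if $\lambda<\lambda_m$, and $0$ if $\lambda_m<\lambda<\lambda_*$.
\end{lemma}
\begin{proof}
If $\lambda<\lambda_m$, then $\Lambda[V]<1$ on a small closed ball. A fixed point of $(1-s)\Psi_\lambda+s\G$ in this ball, $0\le s\le1$, has $q=sL_Vq$. By \eqref{schur} it is radial. Then $\omega=f(|x|)$, so the fixed point is $\Psi_\lambda$. The index is therefore that of a constant map.

If $\lambda>\lambda_m$, then $\Lambda[V]>1$ on a small closed ball. The function $\chi=r^m\cos m\theta-1$ belongs to $\K$. A fixed point of $\G+s\chi$ in the ball has $q=L_Vq+sr^m$. By \eqref{schur}, $s=0$ and $q\equiv0$. So this homotopy has no fixed point on the boundary, and none at all when $s=1$.
\end{proof}

\subsection{Step 3. The global branch}

Let $\Sol$ consist of the nonradial solutions and $(\lambda_m,\Psi_{\lambda_m})$, and let $\CC$ be the component of $\Sol$ containing this point. By Lemmas \ref{regular} and \ref{mode}, $\Sol$ is relatively compact in $\RR\times\K$ and closed in $\RR\times\U$. Hence it is locally compact.

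\begin{lemma}\label{noncompact}
$\CC$ is not compact.
\end{lemma}
\begin{proof}
Otherwise $\CC$ is a compact component of a locally compact metric space, so it lies in a compact and relatively open $\Sol_0\subset\Sol$. Fix $\lambda_-<\lambda_m<\lambda_+<\lambda_*$. A small neighborhood $\OO$ of $\Sol_0$ in $\RR\times\K$ satisfies $\overline\OO\subset\RR\times\U$ and $\overline\OO\cap\Sol=\Sol_0$, and $\overline\OO$ contains no radial solution with $\lambda\notin(\lambda_-,\lambda_+)$. For those $\lambda$ there is no solution on $\pa\OO$. As $\OO$ is bounded, the index on $\OO_{\lambda_\pm}$ is $0$.

Now add to $\OO$ the tube $\{\lambda_-\le\lambda\le\lambda_+,\ \|\Psi-\Psi_\lambda\|_{C^1}<b\}$. For small $b$ its closure lies in $\RR\times\U$ and misses $\Sol\setminus\Sol_0$, and its two ends miss $\overline\OO$. The union has no solution on its relative boundary in $[\lambda_-,\lambda_+]\times\K$. By Lemma \ref{jump}, its index is $0+1$ at $\lambda_-$ and $0+0$ at $\lambda_+$. This contradicts Theorem \ref{index}.
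\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts 1 and 2]
Part 1 follows from Lemmas \ref{regular} and \ref{angular}. By Lemma \ref{noncompact}, some sequence $(\lambda_n,\Psi_n)\in\CC$ converges to a pair $(\lambda,\Psi)$ with $\Psi\in\K\setminus\U$. If a subsequence of $\omega_n$ tended to $f(|x|)$ in $L^1$, the limit would be $(\lambda_*,\Psi_{\lambda_*})$, against Lemma \ref{mode}.

If $\gamma'$ vanishes at a point of $[r_0,1]$, part 2 follows. Otherwise $\gamma$ attains its minimum over $[0,r_0]$, which is $\gamma(r_0)$, at some $r<r_0$. Then $x=(r,0)$ is a critical point of $\Psi$, and it suffices to show that the transition layers approach $x$. Suppose that a disk around $x$ misses them along a subsequence. On this disk $\Psi_n>\gamma_n(r_0)$, so $\omega_n=1$. In the limit $\Psi$ has a local minimum at $x$ and $\Delta\Psi=2\lambda-1<0$ there, which is impossible.
\end{proof}

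\subsection{Step 4. The slope of the level curves}

In this step we assume \eqref{hyp}, and $f$ is either the patch profile or a smooth profile satisfying \eqref{kelvin}. Let $\pa_\alpha$ be the derivative in the fixed direction $e^{i\alpha}$. In $\overline S\setminus\{0\}$, for $-\delta\le\alpha\le\pi/m$, we have $|\theta-\alpha|<\pi/2$ and
\begin{align}\label{direction}
\pa_\alpha\Psi=-\frac mr\cos(\theta-\alpha)\left(\Psi_y+\tan(\theta-\alpha)\Psi_\ph\right).
\end{align}
Since $\Psi_\ph\le0$, at any point where $\pa_{-\delta}\Psi<0$ all these derivatives are negative. The property that we propagate is
\begin{align}\tag{P}\label{cone}
\pa_{-\delta}\Psi<0\quad\text{on }\{x\in\overline B\cap\overline S:\ \Psi(x)\ge0,\ x\ne0\}.
\end{align}

Radial solutions satisfy \eqref{cone}. For any solution that does, \eqref{direction} gives $\Psi_y>|\Psi_\ph|/\kappa$ on that set. Therefore $D_t=\{y>h_t(\ph)\}$, where $h_t$ is even and $C^1$, and
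\begin{align}\label{graphs}
0\le h_t'\le\kappa\ \text{ on }[0,\pi],\qquad h_t(0)=m\log(1/t),\qquad h_t\text{ is nonincreasing in }t.
\end{align}

\begin{lemma}\label{open}
Property \eqref{cone} is open in the set of solutions.
\end{lemma}
\begin{proof}
All solutions near a given one have $\omega=1$ on a fixed disk around $0$. There $\Psi+(1-2\lambda)r^2/4$ is harmonic, bounded and symmetric. As $m\geq3$, we get $\nabla\Psi=-(\frac12-\lambda)x+O(|x|^2)$ uniformly. By \eqref{upper}, $\lambda<\frac12$, so \eqref{cone} holds on a fixed smaller disk. On the remaining compact part of $\overline B\cap\overline S$, \eqref{cone} reads $\min(\Psi,\pa_{-\delta}\Psi)<0$, which is an open condition in $C^1$.
\end{proof}

\begin{lemma}\label{closed}
Let nonradial solutions satisfying \eqref{cone} converge to $(\lambda,\Psi)\in\RR\times\K$. Then $\Psi$ satisfies \eqref{cone}, except possibly at $T$. The sets $D_t=\{\Psi>\gamma(t)\}\cap B$ are bounded by Lipschitz graphs obeying \eqref{graphs}, and \eqref{fixed} holds. Moreover, either $(\lambda,\Psi)$ is a solution satisfying \eqref{cone}, or $\Psi$ is nonradial and $\nabla\Psi(T)=0$.
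\end{lemma}
\begin{proof}
By \eqref{graphs} and Helly's theorem, along a subsequence $h_{t,n}\to h_t$ uniformly in $\ph$ for every $t$. For now let $D_t$ denote $\{y>h_t\}$. Then $\omega_n\to\omega=\int1_{D_t}d\mu$ in $L^1$, $\Psi=N\omega+\frac\lambda2|x|^2+\text{const}$, and $\Psi=\gamma(t)$ on $\pa D_t$.

\emph{Radial limits.} If $\omega$ is radial, then $h_t$ is constant for $\mu$-almost every $t$. Thus $\Psi=\Psi_\lambda$ with $\lambda\le\lambda_*$, and we only need to exclude $\lambda=\lambda_*$. For smooth profiles Lemma \ref{mode} does so. For the patch, $\Psi_{\lambda_*}\equiv0$ on $B$. On the curve $y=h(\ph)$, with $h=h_{1,n}\le\kappa\pi$, Lemma \ref{angular} and \eqref{lower} give
$$h'(\ph)\,\pa_y\Psi_n=-\pa_\ph\Psi_n\ge c\sin\ph\int_0^\pi h'(\beta)\sin\beta\,d\beta,$$
with $c>0$ independent of $n$. Multiplying by $\sin\ph$ and integrating, we see that $\sup_B|\nabla\Psi_n|$ cannot tend to $0$.

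\emph{The boundary and the exterior.} Now let $\omega$ be nonradial, so that $\Psi_\ph<0$ in $S$ by Lemma \ref{angular}. If $0\le y<h_1(\ph)$ and $0<\ph\le\pi$, then $y=h_1(\ph')$ for some $\ph'\in[0,\ph)$, and $\Psi(y,\ph)<\Psi(y,\ph')=0$. Hence $\{\Psi\ge0\}\cap\overline B\subset\overline{D_1}$. Also $\Psi<0$ on $\{y=0,\ 0<\ph\le\pi\}$, so $h_1>0$ on $(0,\pi]$. Proposition \ref{key} now gives $\pa_{-\delta}\Psi<0$ on $\pa D_1\cap\overline S\setminus\{T\}$.

\emph{The interior.} Consider the following three pairs of a direction and a sector:
$$\alpha=-\delta,\ \ S;\qquad\quad\alpha=0,\ \ \{|\theta|<\pi/m\};\qquad\quad\alpha=\pi/m,\ \ \{0<\theta<2\pi/m\}.$$
By \eqref{direction} and reflection, in each case $\pa_\alpha\Psi_n<0$ on the part of the sector in $\overline{D_{1,n}}$. So $\pa_\alpha\omega_n\le0$ in the sector, as a distribution. Since $-\Delta\pa_\alpha\Psi_n=\pa_\alpha\omega_n$, the limit $-\pa_\alpha\Psi$ is nonnegative and superharmonic on the intersection of $D_1$ with the sector. This set is connected, and $-\pa_\alpha\Psi$ is positive on $\pa D_1\cap S$. By the strong maximum principle it is positive on the whole set.

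The first pair gives \eqref{cone} in $D_1\cap S$. The other two give it on the sides of $S$, where $\Psi_\ph=0$. In particular $\Psi_r<0$ in $D_1\setminus\{0\}$, so $D_t=\{\Psi>\gamma(t)\}\cap B$. The final alternative is $\gamma'(1)<0$ or $\gamma'(1)=0$.
\end{proof}

By these two lemmas, \eqref{cone} holds on every connected set of solutions which contains exactly one radial solution.

\subsection{Step 5. The end of the smooth branch}

\begin{proof}[Proof of Theorem \ref{main}, part 3]
By Step 4, \eqref{cone} and \eqref{graphs} hold on $\CC$. This is the bound $|R_t'|\le\kappa R_t$. Every sequence in $\CC$ has a subsequence converging in $\RR\times\K$. Limits in $\RR\times\U$ belong to $\CC$ and are covered by part 1. Consider a limit $(\lambda,\Psi)$ outside $\RR\times\U$, which exists by Lemma \ref{noncompact}. By Lemma \ref{closed} it is nonradial and $\nabla\Psi(T)=0$.

The region $\{y>\kappa|\ph|,\ |\ph|<\pi\}$ lies in $D_1$ and in every $D_{1,n}$. Apart from the vertex, it contains a small closed circular sector with vertex $T$, half-angle $\delta/2$ and axis pointing to the origin. On this sector the functions $-\pa_{x_1}\Psi_n$ are positive and superharmonic. On its circular arc they are bounded below uniformly in $n$, because their limit is positive there. Use polar coordinates $(t,\vartheta)$ at $T$, with $\vartheta$ measured from the axis. Comparison with the harmonic function $t^{\pi/\delta}\cos(\pi\vartheta/\delta)$ gives
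$$-\gamma_n'(r)\ge c(1-r)^{\pi/\delta}$$
near $r=1$. As $\gamma'<0$ on $[r_0,1)$, such a bound holds on all of $[r_0,1]$. By Lemma \ref{regular}, $\omega_n\to\omega$ in every $C^k$. Hence $\omega$ is a rotating $C_c^\infty$ vorticity with $\omega(r,0)=f(r)$.

Its support is $\overline{D_1}$, because $f>0$ on $[0,1)$. By Lemma \ref{closed}, $\nabla\Psi$ vanishes there only at $0$ and at the points $e^{2\pi ij/m}$. So $\pa D_1$ is smooth away from these points.

At $T$, symmetry gives $\Psi_{x_1x_2}=0$, and Lemma \ref{angular} gives $\Psi_{x_2x_2}=\Psi_{\theta\theta}<0$. Moreover $\omega(T)=0$, and $\lambda=-\pa_rN\omega(T)>0$ by the integral in \eqref{upper}. Therefore
$$\Psi_{x_1x_1}=2\lambda+|\Psi_{x_2x_2}|>|\Psi_{x_2x_2}|>0 .$$
So $T$ is a nondegenerate saddle. By the Morse lemma, $D_1$ has a corner there, of angle $2\arctan\sqrt{\Psi_{x_1x_1}/|\Psi_{x_2x_2}|}\in(\frac\pi2,\pi)$.
\end{proof}

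\subsection{Step 6. The end of the branch of patches}

\begin{proof}[Proof of Theorem \ref{patch}]
Dilate $D(s)$ so that $R(0)=1$, and normalize $\Psi=0$ on its boundary. The original $R(0)$ is at least the capacity $1$, so we still have $\min_{\pa D(s)}|\Psi_r|\to0$.

For $s>0$, Lemma \ref{angular} gives $\Psi_\theta<0$ in $S$. Hence $\Psi<0$ in $\overline B\setminus\overline{D(s)}$, and $\Psi>0$ somewhere in $D(s)$. The constant value of $\Delta\Psi$ in $D(s)$ is then negative. So $\Psi>0$ in $D(s)$, and $\gamma'(1)<0$ by Hopf's lemma. Thus the curve consists of solutions for the patch profile, and by Step 4 they satisfy \eqref{cone} and \eqref{graphs}. In particular the dilation factors are bounded.

Given $s_n\to\infty$, a subsequence converges in $\RR\times\K$. Here $\lambda$ is bounded because $\Psi(0)>0$ and \eqref{upper} holds. The limit has a point $x\ne0$ of $\overline B\cap\overline S$ where $\Psi=\Psi_r=0$. By Lemma \ref{closed}, the limit is a noncircular rotating patch $D$ with $\nabla\Psi(T)=0$, and $\pa D$ is $C^1$ away from the points $e^{2\pi ij/m}$.

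It remains to find the angle. The mechanism is known \cite{Ov,WZZ,HTZ}, and we include a short proof. By \eqref{cone}, the outer normal on $\pa D\cap S$ has argument in $[\theta,\frac\pi2-\delta)$. So for $t\le t_0$ small, $D\cap\{|x-T|=t\}$ is a single arc of half-angle $\vartheta(t)\in(\delta,\frac\pi2)$. Expand the kernel of $N$ to second order around $T$ for sources outside $\{|x-T|\le2t\}$. This gives, for $|\xi|\le t$,
\begin{align}\label{strain}
\nabla\Psi(T+\xi)=2\Sigma(t)(\xi_1,-\xi_2)+O(t),\qquad\Sigma(t)=\frac1{4\pi}\int_t^{t_0}\sin2\vartheta(t')\frac{dt'}{t'} .
\end{align}

Suppose that the monotone function $\Sigma$ is bounded. Then $|\nabla\Psi(T+\xi)|\le C|\xi|$. In the coordinates \eqref{coords}, for small $\ph>0$, Lemma \ref{angular} and $h_1\le\kappa\ph$ yield
$$c\ph^2\le-\Psi(0,\ph)=\Psi(h_1(\ph),\ph)-\Psi(0,\ph)\le C\ph\,h_1(\ph).$$
So $\vartheta$ stays away from $\frac\pi2$, and $\Sigma$ is unbounded, a contradiction.

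Hence $\Sigma(t)\to\infty$ as $t\to0$. Integrating \eqref{strain} from $T$ to a point of $\pa D$ gives $\Sigma(t)\cos2\vartheta(t)=O(1)$. Therefore $\vartheta\to\frac\pi4$. By \eqref{strain}, the normal also has one-sided limits at $T$.
\end{proof}

\appendix

\section{Basic integrals}\label{basic}

In both appendices we use the coordinates \eqref{coords}. For a bounded, integrable density $\rho$ supported in $\{y\geq 0\}$, let
$$\NN\rho(y,\ph)=\frac1{2\pi}\iint\log\left|1-e^{y'-y+i(\ph-\ph')}\right|\rho(y',\ph')\,dy'd\ph' .$$
Our densities have compact support or decay exponentially. Then $\Delta\NN\rho=\rho$ and $\NN\rho$ is bounded on $\{y\ge0\}$. For symmetric $\omega$ we have $m^2N\omega=-\NN(e^{-\ep y}\omega)+\text{const}$.

The Green function of the strip $S$ is
\begin{align}\label{GS}
G_S(y,\ph;y',\beta)=\frac1{4\pi}\log\frac{\cosh(y-y')-\cos(\ph+\beta)}{\cosh(y-y')-\cos(\ph-\beta)}
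=\frac1{4\pi}\log\left(1+\frac{2\sin\ph\sin\beta}{\cosh(y-y')-\cos(\ph-\beta)}\right).
\end{align}
It decreases with $|y-y'|$, and
\begin{align}\label{lower}
G_S\ge c\,e^{-|y-y'|}\sin\ph\sin\beta,\qquad\text{while}\quad G_S\le Ce^{-|y-y'|}\sin\ph\sin\beta\ \text{ if }|y-y'|\ge1 .
\end{align}

We call $h$ \emph{admissible} if it is continuous, nonnegative, even, $2\pi$-periodic and nondecreasing on $[0,\pi]$. We then write $\beta(y)=|\{\ph\in[0,\pi]:h(\ph)\le y\}|$.

\begin{lemma}\label{angular}
Let $\omega\in L^\infty(B)$ be symmetric, nonincreasing in $\theta$ on $S$ and not radial. Then $\pa_\theta N\omega<0$ in $S$, and $-\pa_\theta N\omega\ge c\sin m\theta$ on $S\cap\pa B$. If $h$ is admissible, $a$ is bounded and $u=\NN(a(y)1_{\{0<y<h\}})$, then in $S$
\begin{align}\label{sigma}
-u_\ph=\int_0^\infty G_S(\,\cdot\,;y,\beta(y))\,a(y)\,dy .
\end{align}
In particular $-m^2\pa_\ph N1_{\{y>h\}}$ is given by \eqref{sigma} with $a=e^{-\ep y}$.
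\end{lemma}
\begin{proof}
The operator $\NN$ commutes with $\pa_\ph$, and in each case $\rho_\ph$ is an odd measure. Pairing $\ph'$ with $-\ph'$ shows that $-\pa_\ph\NN\rho$ is the $G_S$-potential of $\rho_\ph|_S$. For $\rho=-e^{-\ep y}\omega$ this measure is nonnegative and nonzero, and we apply \eqref{lower}. For $\rho=a1_{\{0<y<h\}}$ it is $a(y)\,dy$, carried by the curve $\ph=\beta(y)$.
\end{proof}

The Poisson kernel of the half cylinder $\{y>0\}$ is $Q_y/2\pi$, where
$$Q_t(\xi)=\frac{\sinh t}{\cosh t-\cos\xi}=\tanh\frac t2\cdot\frac{\cosh t+1}{\cosh t-\cos\xi}.$$
For $t>0$ the quotient $Q_t/t$ decreases in $t$, so $Q_t$ is subadditive in $t$. Direct computation gives
\begin{gather}
Q_t\ge\tanh\tfrac t2,\qquad\pa_tQ_t=Q_t\coth t-Q_t^2,\qquad|\pa_\xi\log Q_t|\le1/\sinh t,\label{Q1}\\
Q_t(\ph-\beta)-Q_t(\ph+\beta)=\frac{2\sin\ph\sin\beta}{\sinh t}\,Q_t(\ph-\beta)\,Q_t(\ph+\beta).\label{Q2}
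\end{gather}
The Dirichlet Green function of the half cylinder with pole $(H,0)$ is
$$G(H;y,\xi)=\frac1{4\pi}\log\frac{\cosh(y+H)-\cos\xi}{\cosh(y-H)-\cos\xi}.$$

\begin{lemma}\label{kernel}
Let $H>0$, $k=G-H\pa_HG$ and $\Phi(s,\xi)=\int_0^sk\,dy$, for $\xi\notin2\pi\mathbb Z$. Then $\Phi\ge0$ for all $s\geq0$. Moreover $\Phi\ge cH$ if $s\ge H/3$ and $|\xi|\le H/2$, with $c>0$ absolute.
\end{lemma}
\begin{proof}
\emph{The case $s\le H$.} The function $k$ is harmonic in $0<y<H$ and vanishes on $y=0$. On $y=H$,
$$4\pi k=\log(1+z)-\frac z{1+z}H\coth H,\qquad z=\frac{2\sinh^2H}{1-\cos\xi}\ge\sinh^2H.$$
This is nonnegative, because $(1+z)z^{-1}\log(1+z)$ is increasing and $2\log\cosh H\ge H\tanh H$. We compare $k$ with
$$k_0=\frac14\,\frac{\sin(\pi y/H)}{\cosh(\pi\xi/H)+\cos(\pi y/H)}.$$
This function is harmonic in $\{0<y<H,\ \xi\in\RR\}$ and vanishes on the boundary except at $(H,0)$. Near that point both $k_0$ and $-H\pa_HG$ equal
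$$\frac H{2\pi}\frac{H-y}{(H-y)^2+\xi^2}+O(1).$$
Since $G\geq0$, the difference $k-k_0$ is bounded below. The maximum principle gives $k\ge k_0$. Both claims follow by integrating $k_0$ and scaling.

\emph{The case $s\ge H$.} The formulas $4\pi\pa_HG=Q_{y+H}+Q_{y-H}$ and $\pa_Hk=-H\pa_H^2G$, and then subadditivity, give
$$4\pi\Phi=\int_0^Ht\,(2Q_t-Q_{s+t}+Q_{s-t})\,dt\ge\int_0^Ht\,(2Q_t-Q_{2t})\,dt.$$
Here
$$2Q_t-Q_{2t}=2Q_t\,\frac{(\cosh t-1)(\cosh t+1+\cos\xi)}{\cosh2t-\cos\xi}\ge0 .$$
For $t\ge|\xi|$ we have $1-\cos\xi\le\cosh t-1$. Thus $Q_t\ge\frac12\coth\frac t2\ge1/t$, and the fraction is at least $\cosh t/(2\cosh t+3)\ge\frac15$. So $4\pi\Phi\ge H/5$ when $|\xi|\le H/2$.
\end{proof}

\section{Estimates on the slope}\label{slope}

Fix $P=(H,p)$ with $H>0$ and $0<p\le\pi$, and define
$$I(u)=u(T)-u(P)+Hu_y(P).$$
Huang, Tong and Zheng \cite{HTZ} work on the cylinder with the potential $u$ of the region between a patch and its circumscribed circle. They prove that $(u-u(T))/y$ is monotone in $y$, which amounts to $I(u)\geq 0$. We need to know in addition that $I(u)$ controls $u_\ph(P)$, with a constant independent of the shape and of its slope.

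\begin{lemma}\label{flat}
Let $h$ be admissible with $h(p)\ge H$, and let $a\ge0$ be bounded and nonincreasing. Put $u=\NN(a1_{\{0<y<h\}})$, $\sigma=-u_\ph$ and $w=\pi-\beta(H/3)$. There is an absolute $c_0>0$ such that
$$I(u)\ge c_0H\left(\sigma(P)+a(H/3)\min(H,w)\right).$$
Moreover $I(u)\ge\int_0^p\sigma(-H,\ph)\,d\ph$.
\end{lemma}
\begin{proof}
All constants in this proof are absolute. Let $W\ge0$ be the bounded harmonic extension of $u(T)-u(0,\cdot)$ to $\{y>0\}$. The Green representation of $u$ gives $I(u)=E(p)+I_1$, where
$$E(\ph)=(W-HW_y)(H,\ph),\qquad I_1=\int_{-\pi}^\pi\int_0^{h(\ph)}k(H;y,\ph-p)\,a(y)\,dy\,d\ph .$$

\emph{The term $I_1$.} Write $a$ as a superposition of indicators of intervals $(0,s)$. Those with $s\ge H/3$ have total weight at least $a(H/3)$. The arc $\{h>H/3\}$ has length $2w$ and contains $p$. Its points within $H/2$ of $p$ thus have measure at least $\min(H/2,w)$. By Lemma \ref{kernel},
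\begin{align}\label{one}
I_1\ge cH\,a(H/3)\min(H,w).
\end{align}

\emph{The term $E$.} Let $P^*=(-H,p)$. We claim that
\begin{align}\label{two}
E(p)\ge c\,\sigma(P^*)\sinh H.
\end{align}
Since $\sigma$ is bounded and harmonic in $\{y<0\}$, we have $W_\ph(y,\ph)=\sigma(-y,\ph)$. By \eqref{sigma}, for $0<\ph<\pi$ this is nonnegative and nonincreasing in $y$. Hence $E'\ge W_\ph(H,\cdot)$ on $(0,\pi)$. By \eqref{Q1}, $2\pi E$ is the convolution of $W(0,\cdot)$ with
$$Q_H\,(1-H\coth H+HQ_H)\ge(1-H/\sinh H)\,Q_H\ge0.$$
In particular $E(0)\ge0$, and therefore
\begin{align}\label{Eint}
E(\ph)\ge\int_0^\ph W_\ph(H,\ph')\,d\ph',\qquad0\le\ph\le\pi.
\end{align}
This proves the last assertion of the lemma.

If $H\ge1$, then $E(p)\ge cW(P)\ge c\,W_\ph(P)\sinh H$ by \eqref{Q1}, which is \eqref{two}.

If $H<1$, then $H\coth H-1\le H^2/3\le\frac34H\tanh\frac H2$. So the kernel above lies between $\frac14HQ_H^2$ and $HQ_H^2$. By \eqref{Q1}, the values of $E$ at two points at distance at most $H$ are comparable. By \eqref{Q2}, the same is true of $W_\ph(H,\ph)/\sin\ph$. Let $p'=\max(p,H)$. For $\ph\in[p'-H/2,p']$ we have $|\ph-p|\le H$ and $\sin\ph\ge\frac12\sin p'\ge\frac12\sin p$. Now \eqref{Eint} gives $E(p)\ge cE(p')\ge c'HW_\ph(P)$, which proves \eqref{two}.

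\emph{The bound for $\sigma(P)$.} We claim that
\begin{align}\label{three}
\sigma(P)\le Ce^{2H/3}\sigma(P^*)+Ca(H/3)\min(H,w).
\end{align}
Let $z=(y,\beta(y))$ and $K(y)=\sinh^2\frac{y+H}2\big/\sinh^2\frac{y-H}2\geq 1$. The second and first expressions in \eqref{GS} give, respectively,
$$G_S(P;z)\le K\,G_S(P^*;z),\qquad G_S(P;z)\le G_S(P^*;z)+\tfrac1{4\pi}\log K.$$
We split the integral \eqref{sigma} at $y=H/3$. For $y<H/3$ we have $K\le4\cosh^2(H/3)$, so this part is at most $4e^{2H/3}\sigma(P^*)$.

For $y>H/3$, both $\sin p$ and $\sin\beta(y)$ are at most $w$. This part is therefore at most
$$\frac{a(H/3)}{4\pi}\int_\RR\log\left(1+\frac{4w^2}{(y-H)^2}\right)dy=a(H/3)\,w .$$
If $H\ge1$ this suffices, as $w\le\pi$. If $H<1$, then $K\le C$ for $y>3H$, and $\int_0^{3H}\log K\,dy\le CH$. So the same part is also at most $C\sigma(P^*)+Ca(H/3)H$. This proves \eqref{three}.

The lemma follows from \eqref{one}, \eqref{two}, \eqref{three} and $He^{2H/3}\le C\sinh H$.
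\end{proof}

We now fix $\delta\in(0,\frac\pi{12}]$ with $e^2\tan2\delta\le c_0$, and put $\kappa=\cot\delta$.

\begin{proposition}\label{key}
There are $m_0\geq 3$ and $\eta_m\in(0,1)$ such that the following holds under \eqref{hyp}. Let $h_t$, $r_0\le t\le1$, be admissible Lipschitz functions satisfying \eqref{graphs}. Let $\omega=\int1_{\{y>h_t\}}d\mu(t)$ and $\Psi=N\omega+\frac\lambda2|x|^2+\mathrm{const}$, with $\lambda\in\RR$. If $H=h_1(p)>0$ and $\Psi(P)=\Psi(T)$, then $\pa_{-\delta}\Psi(P)<0$.
\end{proposition}
\begin{proof}
Note that $H\le\kappa p$. Put $\tau=\tan(\delta+p/m)$, $\Ht=(e^{\ep H}-1)/\ep$ and
$$J(\psi)=\psi(T)-\psi(P)+\Ht\left(\psi_y(P)+\tau\psi_\ph(P)\right).$$
By \eqref{direction} we must show that $J(\Psi)>0$. The functional $J$ vanishes on constants and on $|x|^2=e^{-\ep y}$. Hence
$$m^2J(\Psi)=\int J(\psi_t)\,d\mu(t),\qquad\psi_t=m^2N1_{\{y>h_t\}}.$$
Fix $t$ and write $h=h_t$, $\psi=\psi_t$ and $\sigma=-\psi_\ph$. We have $h(p)\ge H$.

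\emph{Reduction to Lemma \ref{flat}.} Let $y_0=h(0)$ if $h(0)\ge H$, and $y_0=0$ otherwise. Put $M=e^{-\ep y_0}$, $a=\min(e^{-\ep y},M)$, and
$$\psi_0=m^2N1_{\{y>y_0\}},\qquad u_1=\NN(e^{-\ep y}1_{\{y_0<y<h\}}),\qquad u=\NN(a1_{\{0<y<h\}}).$$
Then $\psi=\psi_0+u_1+\text{const}$ and $\sigma=-u_\ph$.

We claim that $J(\psi_0)\ge I(u-u_1)$. If $y_0=0$, both sides vanish. If $y_0\ge H$, then on $[0,H]$ the function $\psi_0$ is affine in $y$ with slope $M/\ep$, and $u-u_1$ is a function of $y$ with second derivative $M$. So
$$J(\psi_0)=M(\Ht-H)/\ep\ge MH^2/2=I(u-u_1).$$

The density of $u_1$ is at most $M$ and is supported in a band of width $2\kappa\pi$. Thus $|\nabla u_1|\le C\kappa M$, and
\begin{align}\label{reduction}
J(\psi)\ge I(u)-\tau\Ht\sigma(P)-C\kappa M(\Ht-H).
\end{align}

\emph{The range $p\le m\delta$.} Here $\ep H\le2\delta\cot\delta\le2$. It follows that
$$\tau\Ht\le e^2H\tan2\delta\le c_0H,\qquad\Ht-H\le e^2\ep H^2,\qquad a(H/3)\ge M/e.$$
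The Lipschitz bound on $h$ gives $\min(H,w)\ge2H/(3\kappa)$. By Lemma \ref{flat} and \eqref{reduction},
\begin{align}\label{largem}
J(\psi)\ge MH^2\left(\frac{2c_0}{3e\kappa}-\frac{C\kappa}m\right),
\end{align}
with $C$ absolute. Choose $m_0\ge\pi/\delta$ so that the bracket is positive for $m\ge m_0$. For these $m$ every $p\le\pi$ lies in the present range, and the proposition is proved.

\emph{Fixed $m\ge3$.} From now on the constants may depend on $m$. We have $\tau\le C$, $H\le C$ and $cH^2\le\Ht-H\le CH^2$.

First let $h(0)\ge\kappa\pi+1$, so that $y_0=h(0)$ and $M=t^2$. For $0\le y\le\kappa\pi$ the expansion of the logarithmic kernel gives
$$\psi=\Gamma y+\text{const}+\tilde\psi,\qquad\Gamma=\frac1{2\pi}\iint_{\{y>h\}}e^{-\ep y}\,dy\,d\ph\ge cM,\qquad\|\tilde\psi\|_{C^2}\le CMe^{-y_0}.$$
Insert the point $(0,p)$ between $T$ and $P$, and use Taylor's formula in $y$. We obtain
$$J(\psi)\ge cMH^2-CMe^{-y_0}H^2+\int_0^p\sigma(0,\ph)\,d\ph-CH\sigma(P).$$
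By \eqref{lower} and \eqref{sigma}, in this range $\sigma$ is comparable to $Z\sin\ph$, where $Z=\int e^{-(1+\ep)y}\sin\beta(y)\,dy\le Me^{-y_0}$. The last two terms therefore add up to at least $Z(cp^2-CHp)\ge-CZH^2$. Consequently there is $Y=Y(m)\geq\kappa\pi+1$ such that
\begin{align}\label{deep}
J(\psi_t)\ge c\,t^2H^2\qquad\text{if }h_t(0)\ge Y.
\end{align}

Next we show that
\begin{align}\label{shallow}
J(\psi_t)\ge-CH^2\qquad\text{if }h_t(0)\le Y.
\end{align}
For $p\le m\delta$ this follows from \eqref{largem}. For $p>m\delta$, let $Z=\int\sin\beta(y)\,dy$. The integrand is supported in $[0,Y+\kappa\pi]$. The last assertion of Lemma \ref{flat} and \eqref{lower} give $I(u)\ge cZ$.

We also have $\sigma(P)\le C\sqrt Z$. This is trivial if $Z=0$. Otherwise, bound $G_S$ by the Green function of the half plane determined by the side of $S$ nearest to $(y,\beta)$:
$$2\pi G_S(P;y,\beta)\le\log\left(1+\frac{\pi\sin\beta}{|y-H|}\right)\le\frac{\pi\sin\beta}{\sqrt Z}+\log_+\frac{\sqrt Z}{|y-H|}.$$
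Integration in $y$ gives the bound. Now \eqref{reduction} yields $J(\psi)\ge cZ-CH\sqrt Z-CH^2$, which implies \eqref{shallow}.

Finally take $\eta_m\le e^{-Y/m}$. By \eqref{hyp}, $\mu((\eta_m,1])=f(\eta_m)\le\eta_m\lambda_*$. Since $\int t^2d\mu=2\lambda_*$, it follows that $\int_{t\le\eta_m}t^2d\mu\ge\lambda_*$. From \eqref{deep} and \eqref{shallow} we get $m^2J(\Psi)\ge\lambda_*H^2(c-C\eta_m)$. This is positive if $\eta_m$ is small enough.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} H. Amann. Fixed point equations and nonlinear eigenvalue problems in ordered Banach spaces. \emph{SIAM Rev.} 18 (1976).
\bibitem{Bu} J. Burbea. Motions of vortex patches. \emph{Lett. Math. Phys.} 6 (1982).
\bibitem{CCG} A. Castro, D. C\'ordoba, J. G\'omez-Serrano. Uniformly rotating smooth solutions for the incompressible 2D Euler equations. \emph{Arch. Ration. Mech. Anal.} 231 (2019).
\bibitem{Da} E. N. Dancer. Global solution branches for positive mappings. \emph{Arch. Ration. Mech. Anal.} 52 (1973).
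\bibitem{DZ} G. S. Deem, N. J. Zabusky. Vortex waves: stationary ``V states'', interactions, recurrence, and breaking. \emph{Phys. Rev. Lett.} 40 (1978).
\bibitem{EFR} A. Enciso, A. J. Fern\'andez, D. Ruiz. Uniformly rotating Euler flows with compactly supported velocity. arXiv:2511.12293.
\bibitem{GHM} C. Garc\'ia, T. Hmidi, J. Mateu. Time periodic solutions close to localized radial monotone profiles for the 2D Euler equations. arXiv:2302.01279.
\bibitem{GHS} C. Garc\'ia, T. Hmidi, J. Soler. Non uniform rotating vortices and periodic orbits for the two-dimensional Euler equations. \emph{Arch. Ration. Mech. Anal.} 238 (2020).
\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi, Y. Yao. Symmetry in stationary and uniformly rotating solutions of active scalar equations. \emph{Duke Math. J.} 170 (2021).
\bibitem{HMW} Z. Hassainia, N. Masmoudi, M. H. Wheeler. Global bifurcation of rotating vortex patches. \emph{Comm. Pure Appl. Math.} 73 (2020).
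\bibitem{HMV} T. Hmidi, J. Mateu, J. Verdera. Boundary regularity of rotating vortex patches. \emph{Arch. Ration. Mech. Anal.} 209 (2013).
\bibitem{HTZ} D. Huang, J. Tong, X. Zheng. Uniformly rotating vortex patches with 90-degree corners. arXiv:2608.13134.
\bibitem{Ov} E. A. Overman II. Steady-state solutions of the Euler equations in two dimensions II. Local analysis of limiting V-states. \emph{SIAM J. Appl. Math.} 46 (1986).
\bibitem{Ra} P. H. Rabinowitz. Some global results for nonlinear eigenvalue problems. \emph{J. Funct. Anal.} 7 (1971).
\bibitem{RS} R.-O. Radu, N. Stevenson. Desingularization of nondegenerate rotating vortex patches. arXiv:2511.18592.
\bibitem{WZZ} Y. Wang, G. Zhang, M. Zhou. Boundary regularity of uniformly rotating vortex patches and an unstable elliptic free boundary problem. arXiv:2306.03498.
\bibitem{WOZ} H. M. Wu, E. A. Overman II, N. J. Zabusky. Steady-state solutions of the Euler equations in two dimensions: rotating and translating V-states with limiting cases I. \emph{J. Comput. Phys.} 53 (1984).
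\end{thebibliography}

\end{document}
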